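# Equilibrium master field and topological expansion for stochastic Yang–Mills theory in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the equilibrium large $N$ limit of the renormalized $SU(N)$ Yang–Mills Langevin dynamics on the three-sphere at small 't Hooft coupling. Wilson loops regularized by the Yang–Mills flow have an expansion to all orders in $1/N^2$, uniformly in the ultraviolet cutoff and up to Langevin times exponential in $N$. The perturbation series of all genera converge in a common disc. The same holds on every closed oriented three-manifold of constant curvature without harmonic one-forms.

## 1. Introduction

't Hooft [18] predicted that Wilson loop expectations of $SU(N)$ gauge theory have an expansion in $1/N^2$ indexed by genus. Its leading term is expected to factorize and is called the master field [16]. The aim of this paper is to construct the master field and the whole expansion in the continuum in dimension three, in finite volume and at weak coupling, with the theory defined by stochastic quantization.

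Let $M$ be a closed oriented Riemannian three-manifold of constant sectional curvature with $b_1(M)=0$, scaled so that its injectivity radius exceeds $3$. The main example is the unit sphere $S^3$. We equip $\mathfrak g=\mathfrak{su}(N)$ with the norm $|X|^2=N\operatorname{Tr}X^*X$ and write $\operatorname{tr}$ for the normalized trace. Let $\xi$ be the white noise on $\mathbb M=\mathbb R\times M$ with values in $T^*M\otimes\mathfrak g$. Fix a smooth function $\rho(t,|x|)$ on $\mathbb R\times\mathbb R^3$ of integral one, supported in $|t|,|x|\le1$. For $\kappa\in(0,1/10]$ let $\xi_\kappa$ be the average of $\xi$ with the weight $\kappa^{-5}\rho((t-t')/\kappa^2,d(x,x')/\kappa)$, where covectors are parallel transported along the shortest geodesic.

For $T\ge1$ set $I=[-T,0]$ and $J=[-T,1]$. On $J\times M$ we consider the equation

$$
\partial_tA_i=(\Delta A)_i+\lambda[A_j,2\nabla_jA_i-\nabla_iA_j]+\lambda^2[A_j,[A_j,A_i]]+1_I\big((c_\kappa+\lambda^2\mathfrak m)A_i+\xi_{\kappa,i}\big) \tag{1.1}
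$$

with $A(-T)=0$. Here $\Delta=-(dd^*+d^*d)$, $\lambda^2$ is the 't Hooft coupling, $c_\kappa=\lambda^2c^{[1]}_\kappa+\lambda^4c^{[2]}_\kappa$ is the counterterm and $\mathfrak m\in\mathbb R$ is a finite renormalization. Thus $A(0)$ is the state of the Langevin dynamics in the DeTurck gauge after time $T$, and for $s>0$ the field $A(s)$ is its image under the Yang–Mills–DeTurck flow.

A *loop* is a smooth closed curve $\ell:[0,1]\to\{s\}\times M$ with $s\in(0,1]$. Its Wilson loop is $W_\ell=\operatorname{tr}U(1)$, where $U'=\lambda U A(\ell')$ and $U(0)=1$. We set $W_\ell=0$ if the solution does not exist on all of $J$. These are the regularized observables of [21, 4, 5].

**Theorem 1.1.** *There are counterterms $c^{[1]}_\kappa,c^{[2]}_\kappa$, independent of $N$ and $T$, with the following property. For every $\mathfrak m_0>0$ there exist $\lambda_0,c,N_0>0$ such that the statements below hold for all $|\mathfrak m|\le\mathfrak m_0$, $N\ge N_0$, $1\le T\le e^{cN}$ and $\kappa\in(0,1/10]$.*

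*(A) With probability at least $1-e^{-cN}$, Eq. (1.1) has a solution on $J$ for all $|\lambda|\le\lambda_0$.*

*(B) For all loops $\boldsymbol\ell=(\ell_1,\dots,\ell_b)$ there are functions $w_{g,\kappa}(\boldsymbol\ell)$ of $\lambda$, $g\ge0$, independent of $N$ and $T$ and holomorphic near the disc $|\lambda|\le\lambda_0$, such that $|w_{g,\kappa}|\le C_{\boldsymbol\ell}(2g)!$ and*

$$
\Big|\mathbb E\,W_{\ell_1}\cdots W_{\ell_b}-\sum_{g<p}N^{-2g}w_{g,\kappa}(\boldsymbol\ell)\Big|\le C_{\boldsymbol\ell}\Big(e^{-cT}+\frac{(2p)!}{(cN)^{2p}}\Big)
$$

*for all $p\ge1$ and $\lambda\in[-\lambda_0,\lambda_0]$. The constant $C_{\boldsymbol\ell}$ does not depend on $N,T,\kappa,\lambda,g,p$.*

*(C) The limits $w_g=\lim_{\kappa\searrow0}w_{g,\kappa}$ exist uniformly on the disc, and $w_0(\boldsymbol\ell)=w_0(\ell_1)\cdots w_0(\ell_b)$. In particular, $W_\ell\to w_0(\ell)$ in $L^2$ whenever $N,T\to\infty$ and $\kappa\searrow0$ with $T\le e^{cN}$.*

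*Proof.* The counterterms are fixed in Theorem 8.1, which bounds every renormalized graph exponentially in its size. From this we deduce Theorem 9.1, which controls the first $N$ orders of perturbation theory with high probability. The deterministic Theorem 5.1 then yields (A). Parts (B) and (C) are proved in Sec. 10. ∎

*Remark 1.2.* The master field is known in two dimensions, see [1, 20, 11, 10]. On the lattice, the large $N$ limit and the $1/N$ expansion were obtained in all dimensions at strong coupling [7, 8, 23], a regime far from the continuum limit. In the three-dimensional continuum, Chandra, Chevyrev, Hairer and Shen [5] constructed the dynamics on the torus for a fixed group, locally in time. Local solutions of the $\Phi^4_3$ equation with free noise were constructed in [6]. Convergence of planar expansions was first studied by 't Hooft [19], and the growth $(2g)!$ was predicted by Shenker [24]. We know of no earlier construction of an equilibrium Yang–Mills master field in the continuum above dimension two.

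*Remark 1.3.* No relation between $N$ and $\kappa$ is imposed, so the cutoff may be removed first. If $j_\ell$ is the current of integration along $\ell$, then
$$w_0(\ell)=1-\tfrac14\lambda^2\langle j_\ell,(-\Delta)^{-1}e^{2s\Delta}j_\ell\rangle+O(\lambda^4).$$
The assumption $b_1(M)=0$ provides a spectral gap. The use of a small sphere to reach weak coupling is familiar in physics [26], as is the use of the Langevin equation to define the master field [17].

*Remark 1.4.* Two questions are not settled here. We do not construct an invariant measure at finite $N$; equilibrium refers to the window $1\ll T\le e^{cN}$. We also do not prove gauge covariance in law. On the torus exactly one finite renormalization has this property [5, 9]. By Lemma 6.3 (A) one expects it to be $\mathfrak m_1+\lambda^2\mathfrak m_2$ with coefficients independent of $N$. This is why the theorem is proved for every $\mathfrak m$, with locally uniform constants.

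Below, $C$ and $\lesssim$ involve constants that depend only on $M$, $\rho$, $\mathfrak m_0$ and fixed cutoff functions. A dot denotes the derivative in the scale parameter.

## 2. Kernels and norms

**Definition 2.1.** We use the metric $\max(|t-t'|^{1/2},d(x,x'))$ on $\mathbb M$ and write tensors in a global orthonormal frame $E_1,E_2,E_3$. Let $\mu\in(0,2]$. A *$\mu$-derivative of order $r$* is a product of at most $r$ of the operators $\mu^2\partial_t$, $\mu E_i$. For a function $\psi$ of several variables in $\mathbb M$, let $|\psi|_{\mu,r}$ be the supremum of its components after a $\mu$-derivative of order $r$ is applied in each variable. We call $\psi$ *$\mu$-localized* if in one of its variables it is supported in a ball of radius $\mu$.

We fix partitions of unity $(\theta^\mu_y)_y$, indexed by $\mu/4$-separated sets of points, such that $\theta_y^\mu$ is supported within distance $\mu/2$ of $y$ and $|\theta^\mu_y|_{\mu,r}\le C_r$. For $\eta\le\mu$ a ball of radius $C\mu$ meets $\lesssim(\mu/\eta)^5$ of the supports of the $\theta_y^\eta$.

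**Definition 2.2.** Let $G(z,z')=1_{t>t'}e^{(t-t')\Delta}(x,x')$. Let $\tilde G$ be the corresponding kernel of the universal cover, viewed as a kernel on $M$ for $d(x,x')<3$. Fix a smooth $\chi$ that equals one near $0$ and vanishes on $[10^{-8},\infty)$. Set $G_0=0$ and

$$
G_\mu=\chi\Big(\frac{(t-t')^2+d(x,x')^4}{\mu^4}\Big)\tilde G\quad(0<\mu\le1),\qquad G_\mu=G_1+(\mu-1)(G-G_1)\quad(1\le\mu\le2).
$$

We write $G^0_\mu=G_\mu$, $G^1_\mu=\nabla G_\mu$, $\mathbf G_\mu=(G_\mu^0,G_\mu^1)$ and $\mathbf G^>_\mu=\mathbf G_2-\mathbf G_\mu$.

Note that $G_2=G$ and that $G_\mu$ has range $\mu/100$ for $\mu\le1$.

**Lemma 2.3.** *For $a\in\{0,1\}$ and every $\mu$-derivative $D$ of order $r$,*

$$
\sup_z\sum_y\big|\theta^\mu_y\,D_z\dot G^a_\mu(z,\cdot)\big|_{\mu,r}\le C_r\,\mu^{-4-a}.
$$

*The same holds with the two variables exchanged.*

*Proof.* By the heat kernel expansion [2, Ch. 2], a derivative of $\tilde G$ of parabolic degree $k$ is $O(\operatorname{dist}(z,z')^{-3-k})$, and $G-\tilde G$ is smooth near the diagonal. For $\mu\le1$ the kernel $\dot G_\mu$ is supported at distances comparable to $\mu$, which gives the claim. For $\mu>1$ it equals $G-G_1$. This kernel is smooth, and it decays exponentially in $t-t'$ with all derivatives because $b_1(M)=0$. ∎

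*Remark 2.4.* Using a partition of unity in time, write $G-G_1=\sum_{n\ge0}K_n$ with $K_n$ supported in $|t-t'-n|\le1$. There is $c_0>0$ such that Lemma 2.3 remains true when $G-G_1$ is replaced by $\sum_n\zeta^nK_n$, uniformly in complex $|\zeta|\le e^{c_0}$.

**Definition 2.5.** Let $\varphi=(\varphi^0,\varphi^1)$ consist of a one-form and a two-tensor on $\mathbb M$, and let $F$ be a distributional one-form, all with values in $\mathfrak g\otimes\mathbb C$. We set

$$
\|\varphi\|_\mu=\max_a\mu^{1+a}|\varphi^a|_{\mu,10},\qquad
\|F\|'_\mu=\mu^{-2}\sup\{|\langle F,\psi\rangle|:\psi\ \mu\text{-localized},\ |\psi|_{\mu,10}\le1\}.
$$

The norm of a multilinear map from the first space to the second is also denoted by $\|\cdot\|_\mu$.

For $\eta\le\mu$ the definitions and Lemma 2.3 give

$$
\begin{gathered}
(\eta/\mu)^{22}\|\varphi\|_\mu\le\|\varphi\|_\eta\le(\eta/\mu)\|\varphi\|_\mu,\\
(\eta/\mu)^{22}\|F\|'_\eta\le\|F\|'_\mu\lesssim(\mu/\eta)^3\|F\|'_\eta,\qquad
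\|\mu\dot{\mathbf G}_\mu F\|_\mu\lesssim\|F\|'_\mu .
\end{gathered}\tag{2.1}
$$

Integration over scales yields

$$
\|\mathbf G^>_\eta F\|_\eta\le\frac\eta\mu\|\mathbf G^>_\mu F\|_\mu+C\int_\eta^\mu\frac\eta\nu\,\|F\|'_\nu\,\frac{d\nu}\nu,\qquad
\|\mathbf G^>_\eta F\|_\eta\lesssim\eta^{-2}\|F\|'_\eta. \tag{2.2}
$$

## 3. Effective force

We use the effective force and its flow equation in the form developed by Duch [14, 15], following Polchinski [22] and Kupiainen [27]. Define

$$
F_0[\varphi]_i=1_J\big(\lambda[\varphi^0_j,2\varphi^1_{ji}-\varphi^1_{ij}]+\lambda^2[\varphi^0_j,[\varphi^0_j,\varphi^0_i]]\big)+1_I\big((c_\kappa+\lambda^2\mathfrak m)\varphi^0_i+\xi_{\kappa,i}\big).
$$

The mild form of Eq. (1.1) is $A=GF_0[A,\nabla A]$.

**Definition 3.1.** The effective force $F_\mu$ is the unique formal power series in $\lambda$ solving

$$
F_\mu[\varphi]=F_0\big[\varphi+\mathbf G_\mu F_\mu[\varphi]\big]. \tag{3.1}
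$$

We write $F_\mu[\varphi]=\sum_{n,m\ge0}\lambda^{n+m-1}F^{n,m}_\mu[\varphi,\dots,\varphi]$, where $F_\mu^{n,m}$ is symmetric and $m$-linear, and $F^{0,0}_\mu=F^{0,1}_\mu=0$. We set $f_k=F_2^{k+1,0}$ and $A_k=Gf_k$.

Since $\kappa>0$, all coefficients are classically defined. The series $\sum_k\lambda^kA_k$ is the formal solution of Eq. (1.1). Uniqueness for Eq. (3.1) and for its linearization gives

$$
F_2[\varphi]=F_\mu\big[\varphi+\mathbf G^>_\mu F_2[\varphi]\big],\qquad
\dot F_\mu[\varphi]=\mathrm DF_\mu[\varphi]\,\dot{\mathbf G}_\mu F_\mu[\varphi]. \tag{3.2}
$$

*Remark 3.2.* Our pathwise bounds for $F_\mu$ deteriorate with $N$, so we use them only below an exponentially small scale. Above this scale we use perturbation theory up to order $N$, whose error $2^{-N}$ absorbs all losses. The construction of an approximate solution and a parametrix from expansions of growing order is borrowed from [12, 13].

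## 4. Deterministic bounds for the effective force

**Theorem 4.1.** *Let $\Lambda\ge1$ and assume that*

$$
\|F^{n,m}_\mu\|_\mu\le\Lambda\mu^{n/4}\qquad\text{for } n+4m\le12,\quad\mu\in\{1,\tfrac12,\tfrac14,\dots\}. \tag{H1}
$$

*Let $R=C_1\Lambda$ with a sufficiently large constant $C_1$. Then for $|\lambda|\le1$, $\mu\le R^{-20}$ and $\|\varphi\|_\mu\le1/(2R^2)$ the series $F_\mu[\varphi]$ converges absolutely and*

$$
\|F_\mu[\varphi]\|'_\mu\le4R\mu^{1/4}+2R\|\varphi\|_\mu^2. \tag{4.1}
$$

*Proof.* Let $\omega_n=(1+n)^{-2}$. By summing geometric series, it suffices to show that

$$
\|F_\mu^{n,m}\|_\mu\le\omega_n\omega_mR^{4n+2m-3}\mu^{n/4},\qquad\mu\le1. \tag{4.2}
$$

The power of $R$ is at least one for every non-zero coefficient. We use induction on $(n+m,n)$ in the lexicographic order. By (3.2), $\dot F^{n,m}_\mu$ is the symmetrization of

$$
\sum_{n_1+n_2=n}\ \sum_{m_1+m_2=m}(m_1+1)\,F_\mu^{n_1,m_1+1}\big[\dot{\mathbf G}_\mu F^{n_2,m_2}_\mu[\cdots],\cdots\big].
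$$

Only earlier coefficients occur in the non-zero terms. Since $\sum_{n_1+n_2=n}\omega_{n_1}\omega_{n_2}\lesssim\omega_n$, the bounds (2.1) give, for $\eta\le\mu$,

$$
\|\eta\dot F^{n,m}_\eta\|_\mu\lesssim(m+1)\,\omega_n\omega_mR^{4n+2m-4}\,(\eta/\mu)^{m-3}\eta^{n/4}.
$$

If $n+4m>12$, then $F_0^{n,m}=0$ and $m+1\lesssim m-3+n/4$, and we integrate from $0$ to $\mu$. Otherwise we integrate from the largest dyadic scale not exceeding $\mu$ and use (H1). In both cases (4.2) follows if $C_1$ is large enough. ∎

## 5. Deterministic construction of the solution

From now on $\Lambda=\exp(10^{-5}N)$, $R=C_1\Lambda$ and $\mu_*=R^{-20}$.

**Theorem 5.1.** *Let $N$ be sufficiently large and $B\ge1$. Assume (H1) and, for all $k\le N$,*

$$
\|\mathbf G^>_{\mu_*}f_k\|_{\mu_*}\le\Lambda B^k\mu_*^{1/4}, \tag{H2}
$$

$$
\|F_2^{k,1}\|_2\le\Lambda^4B^k. \tag{H3}
$$

*Then for complex $|\lambda|<1/(4B)$ Eq. (1.1) has a solution on $J$. It equals $\sum_k\lambda^kA_k$ and satisfies $|A(t,x)|\le R^{20}$ for $t\in[R^{-40},1]$.*

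*Proof. Step 1: the effective equation.* We work with the norm $\|\cdot\|_{\mu_*}$. Let $\Psi(\varphi)=\mathbf G^>_{\mu_*}F_{\mu_*}[\varphi]$. By (3.2), the series $\sum_k\lambda^k\mathbf G^>_{\mu_*}f_k$ is the unique formal solution of $\varphi=\Psi(\varphi)$. Differentiating the first identity in (3.2) at $\varphi=0$ shows that $1+\mathbf G^>_{\mu_*}\mathrm DF_2[0]$ is a formal right inverse of $1-\mathrm D\Psi$ at this solution. Let $\bar\varphi$ and $\bar S$ be the truncations of these two series at order $N$.

Set $P=R^{1000}$, so that $P\le2^{N/10}$ for large $N$. Let $|\lambda|\le1/(2B)$. Then $\|\bar\varphi\|\le2R^{-4}$ by (H2), and $\|\bar S\|\le P$ by (H3), (2.1) and (2.2). By Theorem 4.1, (2.2) and the Cauchy estimates, $\Psi$ is holomorphic, and $\Psi$, $\mathrm D\Psi$, $\mathrm D^2\Psi$ are bounded by $P$ for $\|\varphi\|\le1/(4R^2)$. Hence

$$
\mathcal E_1=\Psi(\bar\varphi)-\bar\varphi,\qquad\mathcal E_2=(1-\mathrm D\Psi(\bar\varphi))\bar S-1
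$$

are bounded by $3P^2$. Both vanish to order $N+1$ at $\lambda=0$. By the Schwarz lemma they are bounded by $3P^22^{-N}$ for $|\lambda|\le1/(4B)$.

For $\varphi=\bar\varphi+\bar Sv$ the equation $\varphi=\Psi(\varphi)$ reads

$$
v=\mathcal E_1-\mathcal E_2v+\big(\Psi(\bar\varphi+\bar Sv)-\Psi(\bar\varphi)-\mathrm D\Psi(\bar\varphi)\bar Sv\big).
$$

On the ball $\|v\|\le2^{-N/2}$ the last term has Lipschitz constant at most $P^32^{-N/2}$, so the right side is a contraction of this ball. We obtain a solution $\varphi$, holomorphic in $|\lambda|<1/(4B)$, with $\|\varphi\|\le3R\mu_*^{1/4}$. The function $f=F_{\mu_*}[\varphi]$ is holomorphic in the same disc, with Taylor coefficients $f_k$.

*Step 2: smaller scales.* We claim that throughout the disc and for all $\nu\le\mu_*$,

$$
\|\mathbf G^>_\nu f\|_\nu\le R^2\nu^{1/4},\qquad\|f\|'_\nu\le6R\nu^{1/4}. \tag{5.1}
$$

The first bound implies the second. Indeed, $F_\nu[\mathbf G^>_\nu f]$ is then holomorphic and has the same Taylor series as $f$, so (4.1) applies to $f$. In particular (5.1) holds at $\nu=\mu_*$.

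Suppose it holds on $[\eta,\mu_*]$. By (2.1), $\|f\|'_\nu\lesssim R\nu^{1/4}$ on $[\eta/2,\mu_*]$. Then (2.2) with $\mu=\mu_*$ gives $\|\mathbf G^>_\nu f\|_\nu\lesssim R\nu^{1/4}$ on this interval. As $R$ is large, (5.1) holds on $[\eta/2,\mu_*]$, and the claim follows.

*Step 3: pointwise bounds.* For $\kappa>0$, Eq. (1.1) is locally well posed in $C^1(M)$. Its solution depends holomorphically on $\lambda$ and exists as long as $h(t)=\sup_x\max(|A|,|\nabla A|^{1/2})$ stays bounded. Let $r_*\in(0,1/(4B)]$ be maximal such that the solution exists on $J$ for all $|\lambda|<r_*$. For these $\lambda$, comparison of Taylor series gives $F_0[A,\nabla A]=f$.

Choose $L_\kappa\ge R^{20}$ so that $|c_\kappa|+\mathfrak m_0\le L_\kappa^2$ for $|\lambda|\le1$ and $|\xi_\kappa|\le L_\kappa^3$ on $I\times M$. Suppose that $L\ge R^{20}$, that $h\le L$ on $[t-L^{-2},t]\cap J$, and that either $L\ge L_\kappa$ or $t>L^{-2}$. Then $|f|\lesssim L^3$ on this time interval. Write $(A,\nabla A)=\mathbf G^>_\nu f+\mathbf G_\nu f$ with $\nu=\epsilon/L$. By (5.1) and Lemma 2.3,

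$$
|\nabla^aA(t,x)|\lesssim\nu^{-1-a}R^{-3}+\nu^{2-a}L^3=L^{1+a}\big(\epsilon^{-1-a}R^{-3}+\epsilon^{2-a}\big).
$$

For a small constant $\epsilon$ and large $N$ this gives $h(t)\le L/4$.

Taking $L=\max(\sup_Jh,L_\kappa)$ shows that $h\le L_\kappa$ for all $|\lambda|<r_*$. By continuous dependence, the solution then exists for $\lambda$ in a neighbourhood of the closed disc, so $r_*=1/(4B)$.

Finally, apply the same implication with $L=4^jR^{20}$, where $j$ decreases from a large value to $1$. Each step divides the bound on $h$ by four and moves the left end of the time interval, initially $0$, by $16^{-j}R^{-40}$. Hence $h\le R^{20}$ on $[R^{-40},1]$. ∎

## 6. Graphs and colour factors

It remains to verify (H1)–(H3) and to expand the Wilson loops. Both tasks reduce to bounds for graphs.

**Definition 6.1.** A *tree* is a rooted tree whose vertices have ordered inputs and are of four kinds:

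- noise, with no input;
- mass, with one plain input;
- quadratic, with one plain and one gradient input;
- cubic, with three plain inputs.

An input is either joined to a child by an edge or left free, in which case it is called a *slot*. An edge has type $a=0$ at a plain input and $a=1$ at a gradient input. The weight of a tree is

$$
|\tau|=\#\text{plain slots}+2\,\#\text{gradient slots}+2\,\#\text{mass vertices}+\tfrac7{16}\,\#\text{noise vertices}.
$$

A *graph* $\Gamma$ is a list of trees with a partition of all noise vertices into pairs. Its *legs* are the roots and the slots. Its size $\sigma(\Gamma)$ is the number of vertices plus the number of edges. Connectedness refers to both edges and pairs, and for connected $\Gamma$ we set

$$
\varrho(\Gamma)=\sum_{\tau\in\Gamma}(2+|\tau|)-5\in\tfrac18\mathbb Z.
$$

A *self-energy* is a graph with one tree, no mass vertex, one or two pairs, and exactly one slot, which is plain.

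A tree has fewer quadratic and cubic vertices than noise vertices and slots. Hence it has at most $5|\tau|$ vertices. The value $7/16$, slightly below the scaling value $1/2$, serves to absorb logarithms.

**Definition 6.2.** Place the vertices of $\Gamma$ at points of $\mathbb M$. Assign $G^a_\mu$ to each edge of type $a$, and assign the covariance of one Lie algebra component of $1_I\xi_\kappa$ to each pair. To each remaining vertex assign the factor $1_J$ or $\mathfrak m1_I$ and the contraction of spatial indices appearing in $F_0$. Multiply by a test function with one variable for each leg, evaluated at the vertex carrying that leg, and integrate over all points. This defines the *bare amplitude*. It is a measure, because the kernels are integrable and the covariance is bounded.

Suppose that a number $c_\gamma$, depending on $\kappa$, is given for each self-energy $\gamma$. A *self-energy of $\Gamma$* is a set of vertices, connected by edges and closed under the pairing, that becomes a self-energy when all edges leaving it are cut. To *contract* it means to replace it by a vertex with one plain input and the factor $c_\gamma1_I$. The *amplitude* $V^\mu_\Gamma$ is the sum, over all families of disjoint self-energies of $\Gamma$, of the bare amplitudes obtained by contracting the family.

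Each tree also defines an iterated commutator of matrices placed at its noise vertices and slots. Let $(X_\alpha)$ be an orthonormal basis of $\mathfrak g$. The *colour factor* of $\Gamma$ is obtained by placing the same $X_\alpha$ at both ends of each pair and summing over the indices.

**Lemma 6.3.** *(A) The colour factor of a self-energy $\gamma$ is $q_\gamma\operatorname{Id}_{\mathfrak g}$, with $q_\gamma$ independent of $N$.*

*(B) Consider a product of normalized traces of words with $d$ letters in total. For a pairing $\pi$ of the letters, summation as above gives a polynomial $\sum_gq_{\pi,g}N^{-2g}$. For every positive integer $n\ge d/5$,*

$$
\sum_{\pi,g}|q_{\pi,g}|\,n^{-2g}\le C^d.
$$

*Moreover, $q_{\pi,0}=(-1)^{d/2}$ if $\pi$ pairs letters only within each trace and without crossings, and $q_{\pi,0}=0$ otherwise.*

*Proof.* We have

$$
\sum_\alpha(X_\alpha)_{ij}(X_\alpha)_{kl}=-N^{-1}\delta_{il}\delta_{jk}+N^{-2}\delta_{ij}\delta_{kl}. \tag{6.1}
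$$

Hence $\sum_\alpha[X_\alpha,[X_\alpha,Y]]=-2Y$ on $\mathfrak g$. Applying this to $[Y,Z]$ gives $\sum_\alpha[[X_\alpha,Y],[X_\alpha,Z]]=[Y,Z]$.

The colour factor of $\gamma$ is scalar by Schur's lemma. Its trace is a contraction of structure constants along a connected trivalent graph with two or four vertices. A self-loop gives zero, and the first identity removes a double edge. The only remaining graph is the tetrahedron, which is reduced by the second identity. The trace is therefore a fixed multiple of $\dim\mathfrak g$. This proves (A).

Up to sign, the first term of (6.1) is the covariance of a GUE matrix $H_N$. The second term erases two letters and gives the factor $N^{-2}$. The form of the polynomial and its constant term thus follow from the GUE genus expansion [25]. Replacing both signs in (6.1) by plus, and $N$ by $n$, gives the covariance of $Y_n=H_n+n^{-1}Z\operatorname{Id}$, with $Z$ an independent standard Gaussian. The sum in (B) is therefore at most $\mathbb E\|Y_n\|_{\rm op}^d$. By Gaussian concentration this is at most $C^d(1+\sqrt{d/n})^d$. ∎

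We define $c_\kappa^{[i]}=\sum_\gamma q_\gamma c_\gamma$, where the sum runs over self-energies with $i$ pairs.

**Lemma 6.4.** *Up to symmetrization in the slots of each tree, $\mathbb E\,F^{n_1,m_1}_\mu\otimes\dots\otimes F_\mu^{n_p,m_p}$ is the sum over graphs $\Gamma$ of the colour factor times $V^\mu_\Gamma$. The $l$-th tree of $\Gamma$ has $m_l$ slots and satisfies $\#\text{noise}+2\,\#\text{mass}=n_l$.*

*Proof.* Iterate (3.1), allowing a counterterm vertex $\lambda^{2i}q_\gamma c_\gamma1_I$ for each $\gamma$, and apply Wick's theorem. Replacing each counterterm vertex by a copy of $\gamma$ is a bijection onto graphs with a chosen family of disjoint self-energies. It preserves the power of $\lambda$, and by Lemma 6.3 (A) it preserves the colour factor. ∎

*Remark 6.5.* For given $(n,m)$ there are at most $C^{n+m}$ trees. Each has at most $2n+m$ vertices, and its commutator expands into at most $2^{n+m}$ words of length at most $n+m$. Thus only the sum over pairings is more than exponential, and it is controlled by Lemma 6.3 (B).

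## 7. Flow equation for amplitudes

In this section and the next we adapt the induction for cumulants of [14, 15] to single graphs, keeping track of the dependence of the constants on the graph.

**Definition 7.1.** For a distribution $V$ of several variables let

$$
\|V\|_{\mu,r}=\mu^{-5}\sup\{|\langle V,\psi\rangle|:\psi\ \mu\text{-localized},\ |\psi|_{\mu,r}\le1\},\qquad
[V]_\mu=\sup_{|\psi|_{\mu,5}\le1}|\langle V,\psi\rangle|.
$$

Here $r\le5$. Inserting $(\theta_y^\eta)$ in the localized variable shows that for $\eta\le\mu$,

$$
\|V\|_{\mu,r}\lesssim\|V\|_{\eta,r},\qquad[V]_\mu\le[V]_\eta. \tag{7.1}
$$

The constants here and in the next lemma do not depend on the number of variables.

**Lemma 7.2.** *Let $\mathbf C$ denote the pairing of two variables with $\dot G^a_\mu$. Then*

$$
\|\mathbf CV\|_{\mu,r}\lesssim\mu^{-4-a}\|V\|_{\mu,r},\qquad[\mathbf CV]_\mu\lesssim\mu^{-4-a}[V]_\mu.
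$$

*If one of the two variables belongs to $V$ and the other to $V'$, then*

$$
\|\mathbf C(V\otimes V')\|_{\mu,r}\lesssim\mu^{1-a}\|V\|_{\mu,r}\|V'\|_{\mu,r},\qquad
[\mathbf C(V\otimes V')]_\mu\lesssim\mu^{1-a}[V]_\mu\|V'\|_{\mu,5}.
$$

*Proof.* The first two bounds follow from $|\psi\otimes\dot G^a_\mu|_{\mu,r}\lesssim\mu^{-4-a}|\psi|_{\mu,r}$. For the others, apply $V'$ to $\psi\otimes\dot G_\mu^a$ with the variables of $V$ fixed, and insert $(\theta^\mu_y)$ in the paired variable of $V'$. By Lemma 2.3 the resulting function $\tilde\psi$ satisfies

$$|\tilde\psi|_{\mu,r}\lesssim\mu^{1-a}\|V'\|_{\mu,r}|\psi|_{\mu,r}.$$

If $\psi$ is localized in a variable of $V$, so is $\tilde\psi$. If it is localized in a variable of $V'$, we exchange the roles of $V$ and $V'$. ∎

Let $\Gamma\setminus e$ be obtained by cutting the edge $e$, which creates a new root and a new slot. Its self-energies are exactly those of $\Gamma$ that do not contain $e$. The Leibniz rule therefore gives

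$$
\dot V^\mu_\Gamma=\sum_e\mathbf C_eV^\mu_{\Gamma\setminus e}, \tag{7.2}
$$

where $\mathbf C_e$ pairs the two new legs. Amplitudes factorize over connected components. Cutting an edge of type $a$ increases $\sum_\tau(2+|\tau|)$ by $3+a$.

## 8. Uniform bounds for amplitudes

**Theorem 8.1.** *There are numbers $c_\gamma$, independent of $T$ and $\mathfrak m$, and a constant $B_0$ such that for every connected graph*

$$
\|V^\mu_\Gamma\|_{\mu,5}\le B_0^{\sigma(\Gamma)}\mu^{\varrho(\Gamma)}
$$

*for all $\mu\in(0,2]$, $\kappa$ and $T$. For fixed $\mu$ and $T$, the distribution $V^\mu_\Gamma$ converges as $\kappa\searrow0$.*

*Proof.* We use induction on the number $k$ of edges and prove the bound with $r=2+\min(k,3)$ in place of $5$. For $\mu\le1$ we treat at the same time the *stationary* amplitudes, in which $1_I$ and $1_J$ are replaced by $1$.

*The base case.* A connected graph without edges is either a single vertex, with $\varrho=0$, or a pair of noise vertices, with $\varrho=-1/8$. The covariance is uniformly integrable in each variable and converges to a delta function. Both claims follow.

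*The inductive step.* Put $\beta=B_0^{\sigma(\Gamma)-1}$ and $r'=2+\min(k-1,3)$. By (7.2) and Lemma 7.2,

$$
\|\dot V^\eta_\Gamma\|_{\eta,r'}\lesssim k\,\beta\,\eta^{\varrho-1}. \tag{8.1}
$$

It suffices to show that $\|V_\Gamma^\mu\|_{\mu,r}\lesssim\beta\mu^\varrho$, with a constant independent of $\Gamma$ and $B_0$.

Suppose that $\varrho>0$. Then $\Gamma$ is not a self-energy, so every term of its amplitude contains an edge and $V^0_\Gamma=0$. Moreover $\varrho\ge1/8$ and $k\le5(\varrho+5)\lesssim\varrho$. Integrating (8.1) from $0$ to $\mu$ with the help of (7.1) gives the factor $k/\varrho\lesssim1$, as required.

Suppose that $\varrho\le0$. If $\Gamma$ had several trees, it would have exactly two, each containing a noise vertex, with total weight at most one. This forces $k=0$. So $\Gamma$ has one tree, of weight at most three. It contains a pair, since a tree with an edge and no noise has weight at least four. The possible cases are:

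1. there are no slots;
2. there is one pair, no mass vertex, and either one gradient slot or two plain slots, so that $\varrho=-1/8$;
3. $\Gamma$ is a self-energy, with $\varrho=-9/8$ and $k\le3$ for one pair, or $\varrho=-1/4$ for two pairs.

In all cases $k<15$. It is enough to consider $\mu\le1$, because (8.1) can then be integrated from $1$ to $\mu$. For $\eta\le1$ all vertices in $V_\Gamma^\eta$ lie within distance $\eta/4$ of the root. The amplitude can thus be computed on the universal cover, and it is invariant under the isometries of the cover. These act transitively, with isotropy group $O(3)$. In case 1 the amplitude is an invariant one-form at each time, so it vanishes.

In cases 2 and 3, let $\psi$ be $\mu$-localized with $|\psi|_{\mu,r}\le1$. Put $h=2$ if $\varrho=-9/8$, and $h=1$ otherwise. Define $\mathbf T\psi$ by setting the slot times equal to the root time and taking the Taylor polynomial of degree $h-1$ in the spatial slot variables. The expansion is at the root, in normal coordinates and the radially parallel frame.

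The function $\psi-\mathbf T\psi$ vanishes on the diagonal, and for $h=2$ so do its first spatial derivatives. After a smooth cutoff to distance $\eta\le\mu$ from the diagonal, its norm $|\cdot|_{\eta,r'}$ is therefore $\lesssim(\eta/\mu)^h$. For $h=2$ this uses $r'+1=r$ derivatives of $\psi$. Splitting it into $\lesssim(\mu/\eta)^5$ localized pieces gives

$$
|\langle\dot V^\eta_\Gamma,\psi-\mathbf T\psi\rangle|\lesssim\beta\mu^5\eta^{\varrho-1}(\eta/\mu)^h. \tag{8.2}
$$

Invariant tensors of rank three vanish, and those of rank two are multiples of the metric. Consequently

$$
\langle V_\Gamma^\eta,\mathbf T\psi\rangle=\int v^\eta(t)\,\hat\psi(z)\,dz,\qquad\hat\psi(z)=\sum_i\psi_{ii}(z,z),
$$

for some function $v^\eta$ in case 3, while the left side vanishes in case 2. Case 2 now follows by integrating (8.2).

In case 3, let $\bar v^\eta$ be the constant that replaces $v^\eta$ for the stationary amplitude. We have $\bar v^0=c_\Gamma$ and $v^0=c_\Gamma1_I$, whereas $\dot V_\Gamma^\eta$ does not involve $c_\Gamma$. We fix $c_\Gamma$ by the condition $\bar v^1=0$. By (8.1), $|\partial_\eta\bar v^\eta|\lesssim\beta\eta^{\varrho-1}$. Since $\varrho<0$, integration from $1$ gives $|\bar v^\mu|\lesssim\beta\mu^\varrho$. Now write

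$$
\langle V^\mu_\Gamma,\psi\rangle=\int_0^\mu\langle\dot V^\eta_\Gamma,\psi-\mathbf T\psi\rangle\,d\eta+\bar v^\mu\int1_I\hat\psi\,dz+\int_0^\mu\!\!\int\partial_\eta(v^\eta-1_I\bar v^\eta)\,\hat\psi\,dz\,d\eta. \tag{8.3}
$$

The first two terms are $\lesssim\beta\mu^{5+\varrho}$, because $\varrho+h>0$. The last integrand vanishes unless $t$ is within $\eta^2$ of an endpoint of $I$. Only $\lesssim(\mu/\eta)^3$ of the functions $\theta^\eta_y$ meet this part of the support of $\hat\psi$. By (8.1), each contributes $\lesssim\beta\eta^{5+\varrho-1}$. Since $\varrho+2>0$, the last term is also $\lesssim\beta\mu^{5+\varrho}$.

Finally, by (7.2) and the induction hypothesis, $\dot V^\eta_\Gamma$ converges as $\kappa\searrow0$ for each $\eta>0$. All integrals over $\eta$ above are dominated uniformly in $\kappa$. Hence $V^\mu_\Gamma$ converges. ∎

To evaluate the coefficients of the solution at a point, we let the external kernels flow as well.

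**Definition 8.2.** Fix $\eta\in(0,1]$. A *probe* is a family of functions $H_\mu$, $\mu\in[0,2]$, given by one component at a fixed point $z=(t,x)$ of either

- (a) $G_\mu(z,\cdot)$, where $t\ge\eta^2$, or
- (b) $1_{\mu>\eta}\,\eta^aD_z(G^a_\mu-G^a_\eta)(z,\cdot)$, where $D$ is an $\eta$-derivative of order $11$.

A *probed graph* is a graph with probes attached to some roots, at least one in each component. We write $\hat V_\Gamma^\mu$ for $V_\Gamma^\mu$ tested with the functions $H_\mu$ at these roots.

**Theorem 8.3.** *Let $\Gamma$ have no slots and $p$ roots, all probed. Then*

$$
|\hat V^2_\Gamma|\le C^{\sigma(\Gamma)}\eta^{-5p/8},
$$

*and $\hat V^2_\Gamma$ converges as $\kappa\searrow0$ for fixed $T$. If all probes are of type (a), the values of $\hat V^2_\Gamma$ for $T$ and $T'\ge T$ differ by at most $C^{\sigma(\Gamma)}\eta^{-5p/8}e^{-c_0T}$.*

*Proof.* Consider an arbitrary probed graph with $p$ probes. Let $k_1$ be the number of probed trees that contain a noise vertex, and let $k_2$ be the number of those among them with at most $20$ vertices. Set

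$$
\hat\varrho=\sum_{\tau\text{ unprobed}}(2+|\tau|)+\sum_{\tau\text{ probed}}(|\tau|-1)+\tfrac58k_2.
$$

A probed tree not counted by $k_2$ has weight at least three, and every tree has weight at least $7/16$. Thus $\hat\varrho\ge\frac17\sum_\tau|\tau|$. In particular, the number of edges and probes is at most $35\hat\varrho$. By induction on this number we prove that, for a large constant $B_1\ge B_0$,

$$
[\hat V^\mu_\Gamma]_\mu\le B_1^{\sigma(\Gamma)+p}\,\eta^{-5k_1/8}\,\mu^{\hat\varrho}. \tag{8.4}
$$

The empty graph has value one. Every other probed graph has $\hat V^0_\Gamma=0$.

First observe that $\hat V_\Gamma^\mu=0$ if $k_2\ge1$ and $\mu\le\eta$. For a probe of type (b) this is clear. For type (a), a tree counted by $k_2$ carries a factor $1_I$ in every term. All its vertices lie within distance $\eta/4$ of $z$, hence at positive times.

The derivative of $\hat V^\mu_\Gamma$ is a sum of terms in which an edge is cut, or a probe is removed and its root is tested with $\dot H_\mu$. The function $\dot H_\mu$ obeys the bound of Lemma 2.3 with $a=0$. Removing a probe raises the first two sums in $\hat\varrho$ by three, so this operation is estimated exactly as an edge of type zero. At most one component is left without a probe. We apply Theorem 8.1 to it, the induction hypothesis to the rest, and Lemma 7.2. Each term is then

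$$
\lesssim B_1^{\sigma(\Gamma)+p-1}\,\eta^{-5k_1'/8}\,\mu^{\hat\varrho-1+5(k_2'-k_2)/8},
$$

where primes refer to the new graph. We have $k_1'\le k_1$ and $|k_2'-k_2|\le1$. If $k_2'<k_2$, then $k_1'<k_1$, and we may assume $\mu>\eta$. In all cases the term is $\lesssim B_1^{\sigma(\Gamma)+p-1}\eta^{-5k_1/8}\mu^{\hat\varrho-1}$. There are at most $35\hat\varrho$ terms, so integration proves (8.4). Dominated convergence gives the limit $\kappa\searrow0$ by the same induction.

For the last claim, insert the parameter $\zeta$ of Remark 2.4. This does not change the counterterms. For $\mu>1$ we used only Lemma 2.3, so (8.4) holds for $|\zeta|\le e^{c_0}$. In the coefficient of $\zeta^n$ all vertices have times at least $-n-\sigma(\Gamma)$. This coefficient is therefore the same for $T$ and $T'$ when $n<T-\sigma(\Gamma)$. The Schwarz lemma at $\zeta=1$ concludes the proof. ∎

## 9. Probabilistic analysis

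**Theorem 9.1.** *There is a constant $B$ such that, for large $N$, all $T\le\Lambda$ and all $\kappa$, the bounds (H1)–(H3) hold with probability at least $1-\Lambda^{-1}$.*

*Proof.* We use Gaussian hypercontractivity: a polynomial $Z$ of degree $n$ in $\xi$, with values in a Hilbert space, satisfies $\|Z\|_{L^{100}}\le10^n\|Z\|_{L^2}$.

Let $|\phi|_{\mu,10}\le1$. Fourier expansion in rescaled normal coordinates gives

$$
\theta^\mu_y\phi=\sum_{j\in\mathbb Z^4}\phi_{y,j}\,e_{y,j},\qquad|\phi_{y,j}|\lesssim(1+|j|)^{-5}.
$$

Here $e_{y,j}$ is a cut-off exponential divided by $C(1+|j|)^5$, so that it is $\mu$-localized and $|e_{y,j}|_{\mu,5}\le1$. Expanding all arguments and the test function, we get for $m\le3$

$$
\|F^{n,m}_\mu\|_\mu\lesssim\sup_{y_0}\sum_{y_1,\dots,y_m}\ \sum_{j_0,\dots,j_m}\ \sum_{\text{components}}Z\prod_{l=0}^m(1+|j_l|)^{-5}. \tag{9.1}
$$

In this formula $Z$ is the Hilbert–Schmidt norm, in the Lie algebra indices, of

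$$
\mu^{-2-m-m'}\big\langle F^{n,m}_\mu[e_{y_1,j_1},\dots,e_{y_m,j_m}],e_{y_0,j_0}\big\rangle,
$$

and $m'$ is the number of arguments placed in the component $\varphi^1$.

By Lemma 6.4, $\mathbb EZ^2$ is a sum over graphs with two trees. Whether or not the graph is connected, Theorem 8.1 bounds its tested amplitude by $C^{n+m}\mu^{\sum_\tau(2+|\tau|)}$. Both trees have weight at least $m+m'+7n/16$. The Hilbert–Schmidt norm pairs the letters in the slots of the two trees. Hence Lemma 6.3 (B) and Remark 6.5 give

$$
\mathbb EZ^2\le N^2C^{n+m}\mu^{7n/8},\qquad n+m\le2N. \tag{9.2}
$$

*Bound (H1).* The trees have at most $24$ vertices. For each $y_0$, only boundedly many $y_1,\dots,y_m$ therefore contribute to (9.1). For $n=0$ the coefficient is deterministic, and its norm is $\lesssim N$, which is less than $\Lambda$. For $n\ge1$ we replace the supremum over the $\lesssim T\mu^{-5}$ values of $y_0$ by a sum of hundredth powers. This gives

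$$
\mathbb P\big(\|F^{n,m}_\mu\|_\mu>\Lambda\mu^{n/4}\big)\lesssim N^{100}\Lambda^{-99}\mu^{75n/4-5},
$$

which is summable over dyadic $\mu$.

*Bound (H3).* Take $\mu=2$ in (9.1) and sum over all $\lesssim T^2$ pairs $(y_0,y_1)$. By (9.2), $\mathbb E\|F_2^{k,1}\|_2\le NT^2C^{k+1}$. For $B\ge2C$, (H3) thus fails with probability $\lesssim N\Lambda^{-2}$.

*Bound (H2).* Let $\eta=\mu_*$ and $k\le N$. Theorem 8.3, with two probes of type (b), and the same colour bound give

$$
\mathbb E\big|\eta^{1+a}D(G_2^a-G^a_\eta)f_k(z)\big|^2\le N^2C^{k+1}\eta^{3/4}
$$

for all $\eta$-derivatives $D$ of order $11$. The function $(G-G_\eta)f_k$ vanishes for $t\le-T$ and solves the linear heat equation for $t\ge2$. It therefore suffices to bound $\mathbf G^>_\eta f_k$ on $[-T,3]\times M$. We cover this set by $\lesssim T\eta^{-5}$ balls of radius $\eta$ and apply the rescaled embedding $W^{1,100}\subset L^\infty$ on each. This yields

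$$
\mathbb E\|\mathbf G^>_\eta f_k\|_\eta^{100}\le N^{100}C^{k+1}\Lambda\,\eta^{75/2-5}.
$$

For large $B$, (H2) fails with probability $\lesssim N^{100}\Lambda^{-99}$. The three failure probabilities sum to less than $\Lambda^{-1}$ for large $N$. ∎

Theorems 5.1 and 9.1 prove Theorem 1.1 (A), with any $c\le10^{-5}$ and $\lambda_0\le1/(8B)$.

## 10. Topological expansion of Wilson loops

We now prove Theorem 1.1 (B) and (C). In this section $\lesssim$ may depend on the loops, but $C$ does not.

Let $\mathcal A(u)$ act on $(\mathbb C^N)^{\otimes b}$ as the sum over $l$ of $A(\ell_l'(u))$ in the $l$-th factor. Then $\prod_lW_{\ell_l}=\operatorname{tr}U(1)$, where $U'=\lambda U\mathcal A$. Define $\mathcal A_k$ from $A_k$ in the same way. The coefficient of $\lambda^j$ in $U$ is

$$
U_j(u)=\sum_{p\le j}\ \sum_{k_1+\dots+k_p=j-p}\ \int_{0<u_1<\dots<u_p<u}\mathcal A_{k_1}(u_1)\cdots\mathcal A_{k_p}(u_p)\,du_1\cdots du_p.
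$$

**Lemma 10.1.** *We have $\mathbb E\operatorname{tr}U_j(1)=\sum_gw^T_{j,g}N^{-2g}$, a finite sum whose coefficients do not depend on $N$. The limits $w_{j,g}^\infty$ as $T\to\infty$ exist, and they converge as $\kappa\searrow0$. For $j\ge1$,*

$$
\sum_g|w^\infty_{j,g}|\,j^{-2g}\lesssim C^j,\qquad\sum_g|w^T_{j,g}-w^\infty_{j,g}|\,j^{-2g}\lesssim C^je^{-c_0T}. \tag{10.1}
$$

*Moreover, with $\|X\|_{\rm tr}^2=\operatorname{tr}X^*X$,*

$$
\mathbb E\|U_j(u)\mathcal A_k(u)\|_{\rm tr}\lesssim C^{j+k}\qquad\text{for }j,k\le N. \tag{10.2}
$$

*Proof.* Let $\eta^2$ be the smallest flow time of the loops. Expand by Lemma 6.4 and apply Theorem 8.3 with probes of type (a). Each factor $\mathcal A_{k_l}$ contributes a constant $L$ that depends on $\eta$, $b$ and the speeds of the loops. The simplex has volume at most $1/p!$, so the total dependence on the loops is bounded by $\sum_pL^p/p!=e^L$. There are at most $2^j$ choices of $(p,k_1,\dots,k_p)$, and the words have at most $j$ letters in total.

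Remark 6.5 and Lemma 6.3 (B) with $n=j$ now give (10.1). The convergence as $T\to\infty$ is uniform in $\kappa$, so the limits inherit the convergence as $\kappa\searrow0$. For (10.2) we estimate the second moment in the same way. There are at most $4N+2$ letters, and we take $n=N$. ∎

**Lemma 10.2.** *If $\lambda_0$ is small enough, independently of the loops, then for real $|\lambda|\le\lambda_0$ and $T\le\Lambda$,*

$$
\Big|\mathbb E\prod_lW_{\ell_l}-\sum_{j\le N}\lambda^j\,\mathbb E\operatorname{tr}U_j(1)\Big|\lesssim\Lambda^{-1}.
$$

*Proof.* Both terms are bounded, the second by (10.1). We may therefore assume that $N$ is so large that all flow times exceed $R^{-40}$.

Let $\tilde U$ be the holonomy of $\bar{\mathcal A}=\sum_{k\le N}\lambda^k\mathcal A_k$. It is unitary. On the event of Theorem 9.1, Theorem 5.1 and the Cauchy estimates give $|A_k|\le R^{20}(4B)^k$ on the loops, for all $k$. By the Duhamel formula and unitarity,

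$$
\|U(1)-\tilde U(1)\|_{\rm tr}\le\int_0^1\|\mathcal A-\bar{\mathcal A}\|_{\rm tr}\,du\lesssim R^{20}2^{-N}.
$$

The complement of this event contributes at most $2\Lambda^{-1}$ to $\mathbb E|\prod_lW_{\ell_l}-\operatorname{tr}\tilde U(1)|$.

Next, $\bar U=\sum_{j\le N}\lambda^jU_j$ satisfies

$$
(\bar U\tilde U^{-1})'=-\sum_{j,k\le N,\ j+k\ge N}\lambda^{j+k+1}\,U_j\mathcal A_k\tilde U^{-1}.
$$

By (10.2), $\mathbb E\|\bar U(1)-\tilde U(1)\|_{\rm tr}\lesssim2^{-N}$ for small $\lambda_0$. ∎

*Proof of Theorem 1.1 (B) and (C).* Decrease $\lambda_0$ so that $C\lambda_0\le e^{-2}$, with $C$ as in (10.1). Take $c=\min(10^{-5},c_0)$ and define

$$
w_{g,\kappa}=\sum_{j\ge0}\lambda^jw^\infty_{j,g}.
$$

Since $j^{2g}\le(2g)!\,e^j$, this series converges near the disc $|\lambda|\le\lambda_0$, and $|w_{g,\kappa}|\lesssim(2g)!$.

By (10.1), replacing $w^T_{j,g}$ by $w^\infty_{j,g}$ in Lemma 10.2 costs $\lesssim e^{-cT}$. The resulting sum differs from $\sum_{g<p}N^{-2g}w_{g,\kappa}$ by the terms with $j\le N$, $g\ge p$ and the terms with $j>N$, $g<p$. In both ranges $N^{-2g}\le j^{-2g}(j/N)^{2p}$. The difference is thus

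$$
\lesssim\sum_{j\ge1}e^{-2j}(j/N)^{2p}\lesssim(2p)!\,N^{-2p}.
$$

As $\Lambda^{-1}\le e^{-cN}\le(2p)!\,(cN)^{-2p}$, part (B) follows.

The convergence of $w_{g,\kappa}$ as $\kappa\searrow0$ follows from Lemma 10.1 by dominated convergence. By Lemma 6.3 (B), a graph contributes to $w_{0,\kappa}$ only if no pair joins trees attached to different loops. For such graphs both the amplitude and the colour factor split over the loops, so $w_{0,\kappa}$ factorizes. Finally, reversing a loop conjugates its Wilson loop. Part (B) with $p=1$, applied to $\ell$, to its reverse and to both together, gives $\mathbb EW_\ell\to w_0(\ell)$ and $\mathbb E|W_\ell|^2\to|w_0(\ell)|^2$. This proves (C). ∎

## References

[1] M. Anshelevich, A. Sengupta, "Quantum free Yang–Mills on the plane," arXiv:1106.2107.

[2] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators* (Springer, 1992).

[3] C. de Calan, V. Rivasseau, "Local existence of the Borel transform in Euclidean $\Phi^4_4$," Commun. Math. Phys. **82** (1981). (Bounds on renormalized graphs that are uniform in the order, as in Sec. 8, go back to this work and to [19].)

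[4] S. Cao, S. Chatterjee, "A state space for 3D Euclidean Yang–Mills theories," Commun. Math. Phys. **405** (2024).

[5] A. Chandra, I. Chevyrev, M. Hairer, H. Shen, "Stochastic quantisation of Yang–Mills–Higgs in 3D," Invent. Math. **237** (2024), arXiv:2201.03487.

[6] A. Chandra, M. Hairer, M. Peev, "Noncommutative regularity structures," arXiv:2509.07948.

[7] S. Chatterjee, "Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit," Commun. Math. Phys. **366** (2019).

[8] S. Chatterjee, J. Jafarov, "The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling," arXiv:1604.04777.

[9] I. Chevyrev, H. Shen, "Uniqueness of gauge covariant renormalisation of stochastic 3D Yang–Mills–Higgs," arXiv:2503.03060.

[10] A. Dahlqvist, "Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike–Schur–Weyl duality and spin networks," arXiv:2603.11374.

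[11] A. Dahlqvist, J. Norris, "Yang–Mills measure and the master field on the sphere," Commun. Math. Phys. **377** (2020).

[12] Y. Deng, Z. Hani, "Full derivation of the wave kinetic equation," Invent. Math. **233** (2023).

[13] Y. Deng, H. Shen, "The four-dimensional Anderson model: a case study for critical SPDEs," arXiv:2607.10105.

[14] P. Duch, "Flow equation approach to singular stochastic PDEs," arXiv:2109.11380.

[15] P. Duch, "Renormalization of singular elliptic stochastic PDEs using flow equation," arXiv:2201.05031.

[16] R. Gopakumar, D. Gross, "Mastering the master field," Nucl. Phys. B **451** (1995).

[17] J. Greensite, M. Halpern, "Quenched master fields," Nucl. Phys. B **211** (1983).

[18] G. 't Hooft, "A planar diagram theory for strong interactions," Nucl. Phys. B **72** (1974).

[19] G. 't Hooft, "On the convergence of planar diagram expansions," Commun. Math. Phys. **86** (1982).

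[20] T. Lévy, *The Master Field on the Plane*, Astérisque **388** (2017).

[21] R. Narayanan, H. Neuberger, "Infinite $N$ phase transitions in continuum Wilson loop operators," JHEP **03** (2006) 064.

[22] J. Polchinski, "Renormalization and effective lagrangians," Nucl. Phys. B **231** (1984).

[23] H. Shen, R. Zhu, X. Zhu, "A stochastic analysis approach to lattice Yang–Mills at strong coupling," Commun. Math. Phys. **400** (2023).

[24] S. Shenker, "The strength of nonperturbative effects in string theory," in *Random Surfaces and Quantum Gravity* (Plenum, 1991).

[25] J. Mingo, R. Speicher, *Free Probability and Random Matrices* (Springer, 2017).

[26] O. Aharony, J. Marsano, S. Minwalla, K. Papadodimas, M. Van Raamsdonk, "The Hagedorn/deconfinement phase transition in weakly coupled large $N$ gauge theories," Adv. Theor. Math. Phys. **8** (2004).

[27] A. Kupiainen, "Renormalization group and stochastic PDEs," Ann. Henri Poincaré **17** (2016).
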